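\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[Theo]{Definition}
\theoremstyle{remark}
\newtheorem{remas}[Theo]{Remarks}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{|\textnormal{D}|}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bT}{\boldsymbol{\Theta}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}


\begin{document}

\title[Blow-up for supercritical Boussinesq systems]{On a transport-diffusion model and blow-up for supercritical Boussinesq systems with a general equation of state}
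\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Euler-Boussinesq system for a mixture. Finitely many scalars are transported and dissipated by $\DD^\beta$, and the buoyancy is a smooth function of these scalars. For every $\beta\in]0,1[$ we construct such a system, with thirteen scalars, and a solution that starts from rest with Schwartz data and blows up in finite time. There is no external force and no boundary. For $\beta\in[1,2]$ every system of this class is globally well-posed, so the threshold for the class is exactly $\beta=1$. The proof rests on a hierarchy of circular vortices along which the diffusing scalars separate points at arbitrarily small scales.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

This paper is about the amount of dissipation that prevents blow-up in Euler-Boussinesq systems. Most of the work concerns the linear transport-diffusion model
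\begin{equation}\label{td}
\left\{\begin{array}{l}
\partial_t\theta+v\cdot\nabla\theta+\bk\,\LL\theta=0,\qquad x\in\RR^2,\\
\textnormal{div}\,v=0,\\
\theta_{|t=0}=\theta_{\rm in}.
\end{array}\right.
\end{equation}
The unknown $\theta$ takes its values in $\RR^n$, the matrix $\bk$ is diagonal with positive entries, and $\LL=\DD^\beta$ is the Fourier multiplier with symbol $|\xi|^\beta$. The vorticity is $\omega=\partial_1v^2-\partial_2v^1$, and $e_2=(0,1)$.

Our first result says that for $\beta<1$ a weak vertical force can create a singular Euler flow in such a way that $\theta$ is a system of coordinates wherever the force acts. Points at distance $R$ are separated by much more than any fixed power of $R$. The notation $R_k^{o(1)}$ is explained in Section \ref{prel}.

\begin{Theo}\label{linear}
Let $\beta\in]0,1[$ and $n=13$. There exist $\bk$ with diagonal entries in $[1,2]$, a datum $\theta_{\rm in}\in\mathcal S(\RR^2)$, a time $T>0$, radii $0<R_k\le2^{-k}$, functions $f_k\in C_c^\infty(]0,T[\times\RR^2)$ with disjoint supports, and a smooth solution on $[0,T[$ of
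$$
\partial_tv+v\cdot\nabla v+\nabla\pi=\sum_{k\ge0}f_k\,e_2,\qquad\textnormal{div}\,v=0,\qquad v_{|t=0}=0,
$$
such that $v$ and $\pi$ are supported in the unit disc and $\|\omega(t)\|_{L^\infty}\to\infty$ as $t\to T$. Moreover, in the variables $z=(t,x/R_k)$, the solution $\theta$ of \eqref{td} and the function $f_k$ have the following properties.
\begin{enumerate}
\item The diameter of $\supp f_k$ is bounded, and $\|f_k\|_{C^m}\le R_k^{1-\beta-o(1)}$ for every $m$.
\item On a neighborhood of $\supp f_k$ of radius $R_k^{o(1)}$ we have $\|\theta\|_{C^m}\le R_k^{-o(1)}$ for every $m$.
\item For all $z\in\supp f_k$ and all $z'\in[0,T[\times\RR^2$,
$$
|\theta(z')-\theta(z)|\ge R_k^{o(1)}\min(1,|z'-z|).
$$
\end{enumerate}
\end{Theo}

The closest earlier result is due to Silvestre, Vicol and Zlato\v s \cite{SVZ}, who showed that a prescribed supercritical drift can make a diffusing scalar discontinuous. Here the drift has to solve the Euler equation with a very small force, and we need injectivity rather than the separation of two points.

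The proof has three ingredients. The first is a stationary Euler flow made of four circular vortices, two of which are rings of thickness $\delta$. In a disc of size $\delta$ where the fluid is at rest, it multiplies the Jacobian matrix of a pair of scalars by a matrix whose two singular values are of order $1/\delta$. Nesting such flows, we lose only a constant factor in oscillation each time the scale is multiplied by $\delta$. The second is analyticity with respect to the diffusivity. A very diffusive scalar ignores the flow, and a dimension count then shows that six generic diffusivities separate points. This count is modeled on Sontag's theorem on parameter identification \cite{Sontag}. The third is the order of the construction: the vortices are grouped into long blocks, and each block is switched on from its smallest scale to its largest.

We turn to the application, which is our main result. Consider the Euler-Boussinesq system with equation of state $b\in C^\infty(\RR^n;\RR)$, $b(0)=0$:
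\begin{equation}\label{bouss}
\left\{\begin{array}{l}
\partial_tv+v\cdot\nabla v+\nabla\pi=b(\theta)\,e_2,\\
\partial_t\theta+v\cdot\nabla\theta+\bk\,\LL\theta=0,\\
\textnormal{div}\,v=0,\\
v_{|t=0}=v_{\rm in},\quad\theta_{|t=0}=\theta_{\rm in}.
\end{array}\right.
\end{equation}
It describes a fluid whose density depends on several diffusing quantities, such as a temperature and some concentrations. Boussinesq models with a vector-valued $\theta$ appear in \cite{Brenier}. The classical system is the case $n=1$, $b(\theta)=\theta$. For data in $H^\infty=\bigcap_sH^s$, the energy method gives a unique local solution.

For the classical system, global regularity was proved by Chae \cite{Chae} when $\beta=2$ and by Hmidi and Zerguine \cite{HZ} when $\beta>1$. Sulaiman \cite{Sul} extended the latter result to nonlinear laws. Hmidi, Keraani and Rousset \cite{HKR} settled the case $\beta=1$, and Ye \cite{Ye} later gave another proof. Hmidi \cite{Hmidi} went slightly below this exponent by treating $\DD/\log^\alpha(\lambda+\DD)$ with $\alpha\le\frac12$. For the present state of the problem with an additional fractional viscosity, see \cite{LWXY}. Without dissipation, singularities have been constructed in the presence of a boundary \cite{CH} or of a force \cite{CLM}; see also the result with a smooth force announced in \cite{ABC}.

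The exponent $\beta=1$ is called critical because the dissipation and the source of vorticity then have the same order. It is not critical for the scaling. Indeed, the rescaled velocity $\ell^{\beta-1}v(\ell^\beta t,\ell x)$ is driven by the buoyancy $\ell^{2\beta-1}b(\theta)$, and $\theta$ is bounded, so the buoyancy becomes negligible at small scales as soon as $\beta>\frac12$. One may therefore ask whether the value $1$ reflects a real obstruction or only a limitation of the known proofs. We know of no previous example of blow-up for a system of the form \eqref{bouss} with $\beta\ge\frac12$.

\begin{Theo}\label{main}
Let $\beta\in]0,1[$, $\LL=\DD^\beta$ and $n=13$. There exist $\bk$ with diagonal entries in $[1,2]$, an equation of state $b\in C_c^\infty(\RR^{13}\setminus\{0\})$, a datum $\theta_{\rm in}\in\mathcal S(\RR^2)$ and a time $T<\infty$ such that the solution of \eqref{bouss} with $v_{\rm in}=0$ belongs to $C([0,T[;H^\infty)$ and satisfies
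$$
\lim_{t\to T}\|\omega(t)\|_{L^\infty}=+\infty.
$$
\end{Theo}

The range of $\beta$ is optimal. This is the content of the next statement, which follows quickly from the tools of \cite{HKR,Hmidi}.

\begin{Theo}\label{global}
Let $\LL=\DD^\beta$ with $\beta\in[1,2]$, or $\LL=\DD/\log^\alpha(\lambda+\DD)$ with $\alpha\in[0,\frac12]$ and $\lambda\ge e^4$. For every $n$, $\bk$ and $b$, and all data in $H^\infty$ with $\textnormal{div}\,v_{\rm in}=0$, the system \eqref{bouss} has a unique solution in $C(\RR_+;H^\infty)$.
\end{Theo}

To pass from Theorem \ref{linear} to Theorem \ref{main}, we write $\sum_kf_k$ as a smooth function of $\theta$. The idea of choosing the nonlinearity after the solution is borrowed from Tao's work on wave systems \cite{Tao}. In our setting the nonlinearity does not enter the equation for $\theta$, so $\theta$ cannot be designed freely. This is the source of the difficulty.

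\begin{remas}
\begin{enumerate}
\item We do not prove blow-up for the classical law $b(\theta)=\theta$. Our function $b$ is made for the purpose, and we do not claim that the number $13$ is minimal. Theorem \ref{main} does show that a proof of global regularity for the classical system, for any $\beta<1$, would have to use a property that fails for mixtures. The maximum principle, the energy inequalities and the smoothing effects for \eqref{td} all hold in our example.
\item At each time the velocity is a stationary solution of the Euler equation. It stays bounded in $C^s$ for every $s<1-\beta$, while $\theta$ is unbounded in $C^s$ for every $s>0$. This follows from \eqref{vk} and \eqref{I3}.
\end{enumerate}
\end{remas}

\section{Notations and preliminaries}\label{prel}

\subsection{Notations}
Until Section \ref{secglobal} we fix $\beta\in]0,1[$ and $\LL=\DD^\beta$. With positive constants $c_\beta,c_\beta'$,
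$$
\LL f(x)=c_\beta\int_{\RR^2}\frac{f(x)-f(y)}{|x-y|^{2+\beta}}dy,\qquad\LL^{-1}f=\Gamma\star f,\qquad\Gamma(x)=c_\beta'|x|^{\beta-2}.
$$

$\bullet$ We write $A\lesssim B$ for $A\le CB$. The inequality $X_k\le R_k^{a-o(1)}$ means that for every $\epsilon>0$ we have $X_k\le C_\epsilon R_k^{a-\epsilon}$ for all $k$. The inequality $X_k\ge R_k^{o(1)}$ means that $1/X_k\le R_k^{-o(1)}$.

$\bullet$ For a vector-valued $f$, $\nabla f$ is the Jacobian matrix. Matrices carry the operator norm.

$\bullet$ We set $B_R=B(0,R)$. For a ball $B$ of radius $R$, $2B$ is the concentric ball of radius $2R$ and
$$
\|f\|_{m,B}=\sum_{j\le m}R^j\|\nabla^jf\|_{L^\infty(B)}.
$$

$\bullet$ We fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and we set
$$
\chi_R(x)=\chi(x/R),\qquad\varpi_R(x)=R^{-\beta}(1+|x|/R)^{-2-\beta}.
$$
Since $\beta<1$, a function $\phi$ supported in $B_{2R}$ satisfies
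\begin{equation}\label{Lphi}
|\LL\phi|\lesssim R\|\nabla\phi\|_{L^\infty}\,\varpi_R.
\end{equation}

$\bullet$ A \emph{flow} is a divergence-free field $u\in C_c^\infty(\RR^2)$. For a scalar $\kappa$ we set
$$
\cA_u=\kappa\LL+u\cdot\nabla.
$$
Unless otherwise stated, $\kappa\in[1,2]$. The \emph{copy} of $u$ in $B(x_0,R)$ is $R^{1-\beta}u((x-x_0)/R)$. This scaling multiplies $\cA_u$ by $R^{-\beta}$, and we use it whenever we change variables.

\subsection{Pairs of vortices}
Sums of disjoint circular vortices are classical stationary solutions of the Euler equation; see for instance \cite{CF}. We group them in pairs so that they can be driven by a vertical force.

\begin{defi}
A \emph{pair} is a flow $U=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ with $\psi=\psi_0(\cdot-A)-\psi_0(\cdot-A')$. Here $\psi_0$ is smooth and radial, $A-A'$ is horizontal, and the two terms are supported in disjoint closed discs of equal radius centered at $A$ and $A'$. The \emph{hull} of the pair is the convex hull of these discs.
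\end{defi}

For a pair we have $\psi=\partial_1\zeta$, with $\zeta$ smooth and supported in the hull. Hence
$$
U=U^\flat e_2-\nabla\partial_2\zeta,\qquad U^\flat:=\Delta\zeta.
$$
Moreover $U\cdot\nabla U$ is the gradient of a function that is radial in each disc and vanishes outside them. We extend $\flat$ by linearity. If $v(t)$ is a combination, with smooth time-dependent coefficients, of finitely many pairs with disjoint hulls, then
\begin{equation}\label{euler}
\partial_tv+v\cdot\nabla v+\nabla\pi=\partial_tv^\flat\,e_2,
\end{equation}
with $\pi$ smooth and supported in the hulls.

\section{Maximum principle and correctors}

\subsection{Estimates independent of the drift}
In this section the unknown $w$ is smooth, has bounded derivatives and tends to zero at infinity. The first lemma is an application of Nash's argument \cite{Nash}.

\begin{lem}\label{max}
Let $\kappa>0$, $\eps\ge0$, and let $u(t)$ be a smooth family of flows. Assume that for $t\ge t_0$
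$$
|\eps\partial_tw+\cA_uw|\le\sum_jK_j\,\varpi_{R_j}(\cdot-x_j).
$$
Then $\|w(t)\|_{L^\infty}\le\|w(t_0)\|_{L^\infty}+C\kappa^{-1}\sum_jK_j$, where $C$ depends only on $\beta$. If $\eps=0$, the first term on the right can be omitted.
\end{lem}

\begin{proof}
For $\eps>0$ we rescale time so that $\eps=1$. The propagator $\mathcal P(t,s)$ preserves positivity and is a contraction on every $L^p$, see \cite{CC}. The energy identity and the inequality $\|f\|_{L^2}^{2+\beta}\lesssim\|f\|_{\dot H^{\beta/2}}^2\|f\|_{L^1}^\beta$ show that its norm from $L^1$ to $L^2$ is at most $C(\kappa(t-s))^{-1/\beta}$. The same holds for its adjoint. Therefore
$$
\|\mathcal P(t,s)\varpi_R(\cdot-x_j)\|_{L^\infty}\lesssim\min\big(R^{-\beta},R^{2-\beta}(\kappa(t-s))^{-2/\beta}\big).
$$
The integral of the right-hand side over $s<t$ is $C/\kappa$, and Duhamel's formula gives the result. If $\eps=0$, we regard $w$ as a stationary solution and let $t_0\to-\infty$. Then $\mathcal P(t,t_0)w\to0$ uniformly, because $w$ is a uniform limit of integrable functions.
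\end{proof}

\begin{lem}\label{static}
Let $u$ be a flow, $S\in C_c^\infty$ and $\operatorname{Re}\kappa>0$. The equation $\cA_uw=S$ has a unique solution in $\bigcap_{s\ge\beta/2}\dot H^s$. It is holomorphic in $\kappa$ and depends smoothly on $u$ and $S$. Locally uniformly in $\kappa$,
$$
\|w\|_{C^1}\le C(1+\|u\|_{C^3})^C\|S\|_{H^3\cap L^1}.
$$
\end{lem}

\begin{proof}
Since $\textnormal{div}\,u=0$, we have $\operatorname{Re}\kappa\,\|w\|_{\dot H^{\beta/2}}\le\|S\|_{\dot H^{-\beta/2}}$ and, for integers $m\ge1$,
$$
\operatorname{Re}\kappa\,\|\nabla^mw\|_{\dot H^{\beta/2}}^2\le C_m\|u\|_{C^m}\|\nabla w\|_{H^{m-1}}^2+\|\nabla^mS\|_{L^2}\|\nabla^mw\|_{L^2}.
$$
Interpolation between $\dot H^{\beta/2}$ and $\dot H^{m+\beta/2}$ gives bounds that are polynomial in $\|u\|_{C^m}$. They are unchanged if we add $-\nu\Delta$ to the operator. Existence then follows from the Lax--Milgram lemma in $\dot H^{\beta/2}\cap\dot H^1$ by letting $\nu\to0$. The same bounds give uniqueness and, when applied to difference quotients, the dependence on the parameters.
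\end{proof}

\begin{defi}
For a smooth function $f$, the \emph{corrector} $W_uf$ is the solution of $\cA_uw=-u\cdot\nabla f$. Writing $x$ for the identity map, we set $\Theta_u=x+W_ux$. This is a map from $\RR^2$ to $\RR^2$.
\end{defi}

The next lemma describes the effect of inserting a flow in a region where the fluid is at rest. Its constants depend only on $\beta$.

\begin{lem}\label{insert}
Let $\kappa>0$ and $R\ge1$. Let $u_1,u_2$ be flows such that $u_2$ is supported in $B_1$ and $u_1=0$ on $B_{2R}$. Let $w$ solve $\cA_{u_1+u_2}w=-u_2\cdot\nabla f$, and set $W=W_{u_2}f$. Then
\begin{gather}
\|w\|_{L^\infty}\lesssim\|\nabla f\|_{L^\infty(B_2)},\label{univ}\\
|W(x)|\lesssim\|W\|_{L^\infty}|x|^{\beta-2},\qquad|[\LL,\chi_R]W|\lesssim\|W\|_{L^\infty}R^{\beta-2}\varpi_R,\label{comm}\\
\|w-W\|_{L^\infty}\lesssim R^{\beta-2}\|W\|_{L^\infty}.\label{ins}
\end{gather}
\end{lem}

\begin{proof}
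Set $\phi=\chi\,(f-f(0))$. Then $\cA_{u_1+u_2}(w+\phi)=\kappa\LL\phi$, and \eqref{univ} follows from \eqref{Lphi} and Lemma \ref{max}.

Outside $B_1$ we have $\LL W=0$. The maximum principle gives $|W|\le C\|W\|_{L^\infty}\Gamma\star\chi$, which is the first part of \eqref{comm}. Next,
$$
[\LL,\chi_R]W(x)=c_\beta\int\frac{\chi_R(x)-\chi_R(y)}{|x-y|^{2+\beta}}W(y)\,dy.
$$
By scaling, the second part of \eqref{comm} reduces to
$$
\int\frac{|\chi(x)-\chi(y)|}{|x-y|^{2+\beta}}|y|^{\beta-2}dy\lesssim(1+|x|)^{-2-\beta}.
$$
For $|x|\le\frac12$ only $|y|\ge1$ contributes, and for $|x|\ge4$ only $|y|\le2$ contributes. For the remaining $x$ the two singularities are separated and integrable. This proves the inequality.

Finally $\cA_{u_1+u_2}(w-\chi_RW)=-\kappa[\LL,\chi_R]W$, so \eqref{ins} follows from \eqref{comm} and Lemma \ref{max}.
\end{proof}

\subsection{Interior smoothing effect}

\begin{lem}\label{interior}
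Let $m\in\NN$, $\eps\ge0$, $K\ge2$, and let $B$ be a ball of radius $R$. Assume that $\eps\partial_tw+\cA_uw=S$ on $[t_0,t_1]\times2B$ and that $\|u(t)\|_{m+3,2B}\le KR^{1-\beta}$. Then
$$
\sup_t\|w\|_{m,B}\le K^{C_m}\Big(\sup_t\|w\|_{L^\infty(\RR^2)}+R^\beta\sup_t\|S\|_{m+3,2B}+\|w(t_0)\|_{m+3,2B}\Big),
$$
where $C_m$ depends only on $m$ and $\beta$. If $\eps=0$, the last term can be omitted.
\end{lem}

\begin{proof}
We may take $B=B_1$. Denote by $\mathcal N$ the quantity in parentheses. Let $\zeta,\tilde\zeta\in C_c^\infty(B_2)$ with $\tilde\zeta=1$ near $\supp\zeta$. The function $g=\zeta w$ solves
$$
\eps\partial_tg+\kappa\LL g+\tilde\zeta u\cdot\nabla g=S':=\zeta S+(u\cdot\nabla\zeta)w+\kappa[\LL,\zeta]w.
$$
The commutator $[\LL,\zeta]$ is bounded on every $H^s$, because $\big||\xi|^\beta-|\eta|^\beta\big|\le|\xi-\eta|^\beta$. The operator $\zeta\LL(1-\tilde\zeta)$ maps $L^\infty$ to every $H^s$. Thus for $\beta/2\le s\le m+2$,
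$$
\|S'\|_{H^{s-\beta/2}}\lesssim K\|\tilde\zeta w\|_{H^{s-\beta/2}}+\mathcal N.
$$
The energy estimate in $H^s$ reads
$$
\frac\eps2\frac{d}{dt}\|g\|_{H^s}^2+c\|g\|_{H^{s+\beta/2}}^2\le CK\|g\|_{H^s}^2+\|S'\|_{H^{s-\beta/2}}\|g\|_{H^{s+\beta/2}}.
$$
Using $\|g\|_{H^s}^2\le\|g\|_{H^{s-\beta/2}}\|g\|_{H^{s+\beta/2}}$ we find, uniformly in $\eps$,
$$
\sup_t\|\zeta w\|_{H^s}\lesssim K\sup_t\|\tilde\zeta w\|_{H^{s-\beta/2}}+\mathcal N.
$$
We start from $L^2$ and iterate with nested cut-off functions until $s>m+1$.
\end{proof}

Other positive values of $\kappa$ are covered by dividing the equation by $\kappa$.

\section{Amplification of gradients}

\subsection{The cell}
By \eqref{univ}, a flow in the unit disc produces oscillations of size at most $C$. We show that it can produce oscillations of this size, in two independent directions, across an arbitrarily small disc at rest.

\begin{prop}\label{cell}
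There exists $c_0>0$ such that for every small $\delta>0$ one can find a flow $U$ and a point $P\in B_{1/2}$ with the following properties. The flow $U$ is the sum of two pairs whose hulls are disjoint and contained in $B_1\setminus B(P,c_0\delta)$. Moreover $\|\operatorname{curl}U\|_{L^\infty}\ge1$ and
$$
|\nabla\Theta_U(P)^{-1}|\le\delta/c_0\qquad\text{for all }\kappa\in[1,2].
$$
\end{prop}

\begin{proof}
By scaling, it suffices to work in a disc whose radius does not depend on $\delta$. All the estimates below are uniform in $\kappa\in[1,2]$.

\underline{\it Step 1: a thin ring.}
Identify $\RR^2$ with $\CC$. Fix an odd function $\varphi\in C_c^\infty(]-1,1[)$ with $\int\eta\varphi(\eta)d\eta\ne0$. For a small constant $s>0$, set
$$
u(x)=s\,\delta^{-\beta}\varphi(\eta)\,x^\perp,\qquad\eta=\frac{|x|-1}{\delta}.
$$
By rotation invariance, $W_ux=h_\delta(\eta)\,x$ with $h_\delta$ complex-valued. The identity $\kappa W_ux=-\Gamma\star(u\cdot\nabla\Theta_u)$ becomes
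$$
h_\delta=-\frac{is}{\kappa}\cK_\delta(1+h_\delta),\qquad\cK_\delta g(\eta)=\int k_\delta(\eta,\eta')\varphi(\eta')g(\eta')\,d\eta',
$$
where, with $r=1+\delta\eta$ and $r'=1+\delta\eta'$,
$$
k_\delta(\eta,\eta')=c_\beta'\,\delta^{1-\beta}\frac{r'^2}{r}\int_{-\pi}^{\pi}\frac{\cos\phi\;d\phi}{\big(\delta^2(\eta-\eta')^2+4rr'\sin^2(\phi/2)\big)^{1-\beta/2}}.
$$
Substitute $\phi=\delta\xi$ and recall that $\beta<1$. For bounded $\eta,\eta'$ we get $|k_\delta|\lesssim|\eta-\eta'|^{\beta-1}$, and $k_\delta\to c|\eta-\eta'|^{\beta-1}$ locally uniformly off the diagonal, with $c>0$. So $\cK_\delta$ converges to the corresponding operator $\cK$, in norm from $C([-1,1])$ to $C(I)$, for every compact interval $I$. If $s$ is small it follows that, locally uniformly,
$$
h_\delta\longrightarrow h=\sum_{j\ge1}(-is/\kappa)^jg_j,\qquad g_j=\cK^j1.
$$
The functions $g_j$ are real, and the series can be differentiated for $\eta>1$.

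As $\eta\to+\infty$, $g_1'$ is equivalent to a nonzero multiple of $\eta^{\beta-3}$. Since the kernel $|\eta|^{\beta-1}$ is positive definite, $\int\varphi g_1>0$, and so $g_2'$ is equivalent to a nonzero multiple of $\eta^{\beta-2}$. Thus $g_2'/g_1'$ is not constant at infinity, and there is $\eta_0>2$ at which $g_1'g_2''-g_1''g_2'\ne0$. The determinant of the plane vectors $h'(\eta_0)$ and $h''(\eta_0)$ is then a nonzero multiple of $(s/\kappa)^3$, up to $O(s^4)$. We fix $s$ so small that these vectors are independent for all $\kappa\in[1,2]$.

Let $M$ be the real matrix sending $ih'(\eta_0)$ to $(1,0)$ and $ih''(\eta_0)$ to $(0,2)$, and set $M_\nu=\operatorname{diag}(\nu^{-1},\nu^{-2})M$. By Taylor's formula, as $\nu\to0$,
\begin{equation}\label{taylor}
M_\nu\big(ih(\eta_0+\nu z_2)-ih(\eta_0)\big)\longrightarrow Q(z):=(z_2,z_2^2)\quad\text{in }C^1(B_2).
\end{equation}

\underline{\it Step 2: the opposite ring.}
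For large $d$, consider the pair $u_1=u-u(\cdot-de_1)$. Its hull lies in $\{|x_2|\le1+\delta\}$. Split the source $-u_1$ of $W_{u_1}x$ into its two parts, and apply Lemma \ref{insert} to each. We obtain, uniformly in $\delta$,
$$
\|W_{u_1}x\|_{L^\infty}\lesssim1,\qquad\|W_{u_1}x-W_ux\|_{L^\infty(B_2)}\lesssim d^{\beta-2}.
$$
Set $P=(0,1+\delta\eta_0)$. The flow $u_1$ vanishes on $B(P,\delta)$. By Lemma \ref{interior}, the functions $y\mapsto(W_{u_1}x)(P+\delta y)$ are bounded in $C^2(B_{1/2})$. By interpolation, they are as close as we wish to $ih(\eta_0+y_2)$ in $C^1(B_{1/2})$ when $d$ is large and $\delta$ is small.

Let $\epsilon>0$. In view of \eqref{taylor}, we can choose first $\nu\le\epsilon$ and then $d$ so that, for all small $\delta$,
\begin{equation}\label{closeQ}
\|\nabla(f-Q)\|_{L^\infty(B_2)}\le\epsilon,\qquad\text{where }f(z)=M_\nu\Theta_{u_1}(P+\nu\delta z).
\end{equation}

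\underline{\it Step 3: from rank one to rank two.}
Let $V=\nabla^\perp\psi$ be the pair with centers $A=(0,-\frac12)$ and $A'=(\frac12,-\frac12)$, built from a nonzero bump $\psi_0\ge0$ with small support. Its hull lies in $B_1\setminus B_{1/4}$. We have
$$
\partial_1^2\Gamma(z)=c_\beta'(2-\beta)|z|^{\beta-4}\big((4-\beta)z_1^2/|z|^2-1\big),
$$
which is negative at $A$ and positive at $A'$. Hence $I_0:=\int\partial_1^2\Gamma(z)\,z_2\,\psi(z)\,dz>0$. We note for later use that
\begin{equation}\label{evec}
e_*:=(\Gamma\star V)(0)\ne0.
\end{equation}
Indeed its second component is $-\int\psi\,\partial_1\Gamma$; the bump at $A$ contributes zero, and $\partial_1\Gamma<0$ near $A'$.

For small $a>0$, Lemma \ref{max} gives
$$
W_{aV}Q=-\frac a\kappa\,\Gamma\star(V\cdot\nabla Q)+O(a^2)
$$
in $L^\infty$. By Lemma \ref{interior} this also holds in $C^1$ near the origin. The second component of $V\cdot\nabla Q$ is $2z_2\partial_1\psi$, so
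$$
\det\nabla(Q+W_{aV}Q)(0)=\frac{2a}{\kappa}I_0+O(a^2).
$$
We fix $a$ so that this determinant is positive for all $\kappa\in[1,2]$.

Let $U$ be the sum of $u_1$ and of the copy of $aV$ in $B(P,\nu\delta)$. In the variable $z$, the flow $u_1$ vanishes on $B_{1/\nu}$, and $M_\nu\Theta_U=f+w$ with $\cA_Uw=-aV\cdot\nabla f$. By \eqref{univ}, \eqref{ins} and \eqref{closeQ},
$$
\|w-W_{aV}Q\|_{L^\infty}\lesssim\epsilon.
$$
Since $\LL(w-W_{aV}Q)=0$ on $B_{1/4}$, the gradient at the origin obeys the same bound. We fix $\epsilon$ small. Then $\nabla_z(M_\nu\Theta_U)(0)$ has a bounded inverse. Since $\nu$ and $d$ are now fixed, this gives $|\nabla\Theta_U(P)^{-1}|\lesssim\delta$. The assertions on the hulls hold by construction, and the vorticity of the rings tends to infinity as $\delta\to0$.
\end{proof}

\subsection{Chains of cells}
Let $\mu\le\min(c_0/4,1/4)$ be a small constant, independent of $\delta$. Set
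$$
\rho=\mu\delta,\qquad P_0=0,\qquad P_{j+1}=P_j+\rho^jP,\qquad P_\infty=\lim_jP_j.
$$
Let $U_j$ be the copy of $U$ in $B(P_j,\rho^j)$. These balls are nested, and the hulls of $U_0,\dots,U_{j-1}$ do not meet $B(P_j,c_0\rho^j/\mu)$. For $a\in[0,1]$ we define
$$
\Theta_N=\Theta_N^{a,\kappa}=\Theta_{aU_0+U_1+\dots+U_N},\qquad\Theta_{-1}=x,\qquad w_N=\Theta_N-\Theta_{N-1}.
$$

\begin{lem}\label{chain}
If $\mu$ and $\delta$ are small enough, the following holds with $C$ independent of $\delta$.
\begin{enumerate}
\item For all $\kappa>0$ and $a\in[0,1]$,
$$
\rho^N\|\nabla\Theta_{N-1}\|_{L^\infty(B(P_N,2\rho^N))}\le2^{-N},\qquad\|w_N\|_{L^\infty}\le C2^{-N}.
$$
\item For $\kappa\in[1,2]$ and $a=1$, we have $\Theta_{N-1}(P_N+\rho^Ny)=M_NZ_N(y)$, where $M_N$ is a matrix and
$$
|M_N^{-1}|\le C^N,\qquad\|\nabla Z_N-I\|_{L^\infty(B_2)}\le\sqrt\mu.
$$
\end{enumerate}
\end{lem}

\begin{proof}
{\bf(1)} Call $\epsilon_N$ the first quantity, so that $\epsilon_0=1$. With the drift of $\Theta_N$ we have $\cA w_N=-U_N\cdot\nabla\Theta_{N-1}$, with an additional factor $a$ when $N=0$. Thus $\|w_N\|_{L^\infty}\lesssim\epsilon_N$ by \eqref{univ}. On $B(P_{N+1},c_0\delta\rho^N)$ we have $\LL w_N=0$. Lemma \ref{interior} then gives $\epsilon_{N+1}\le(\rho+C\mu)\epsilon_N\le\epsilon_N/2$.

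{\bf(2)} We argue by induction, starting from $M_0=I$. By \eqref{univ} and \eqref{ins},
$$
\widetilde Z(y):=M_N^{-1}\Theta_N(P_N+\rho^Ny)=Z_N+W_Uy+E,\qquad\|E\|_{L^\infty}\lesssim\sqrt\mu.
$$
Both $E$ and the bounded function $W_Uy$ are annihilated by $\LL$ on $B(P,c_0\delta)$. Hence
$$
\nabla\widetilde Z(P)=\nabla\Theta_U(P)+O(\sqrt\mu/\delta),
$$
and the oscillation of $\nabla\widetilde Z$ on $B(P,2\rho)$ is at most $2\sqrt\mu+C\mu/\delta$. For small $\mu$, Proposition \ref{cell} gives $|\nabla\widetilde Z(P)^{-1}|\le2\delta/c_0$. Set $M_{N+1}=\rho M_N\nabla\widetilde Z(P)$. Then $|M_{N+1}^{-1}|\le\frac{2}{c_0\mu}|M_N^{-1}|$. Moreover $\nabla Z_{N+1}(y)=\nabla\widetilde Z(P)^{-1}\nabla\widetilde Z(P+\rho y)$, so
$$
\|\nabla Z_{N+1}-I\|_{L^\infty(B_2)}\le C(\delta\sqrt\mu+\mu)\le\sqrt\mu.\qedhere
$$
\end{proof}

In particular $\Theta_N$ converges uniformly to a continuous map $\Theta_\infty$, and $\|\Theta_N-x\|_{L^\infty}\le C$ for all $N\le\infty$.

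\section{Separation of points}

\subsection{Generic diffusivities}
We use the two-constants theorem in the following form. Let $\mathcal D$ be a disc centered on the real axis and let $\tau\in]0,1[$. There is a concentric disc $\mathcal D_\tau$ such that, for every holomorphic function $g$ and all $0<\epsilon\le A$,
\begin{equation}\label{two}
|g|\le A\text{ on }\mathcal D,\quad|g|\le\epsilon\text{ on }\mathcal D\cap\RR\quad\Longrightarrow\quad|g|\le A^{1-\tau}\epsilon^\tau\text{ on }\mathcal D_\tau.
\end{equation}

\begin{lem}\label{count}
Let $Z\subset\RR^5$ and $F:\,]0,\infty[\times Z\to\RR^2$. Assume that
\begin{enumerate}
\item each $\kappa>0$ has a complex neighborhood to which the functions $F(\cdot,z)$ extend holomorphically, with a bound independent of $z$;
\item $F(\kappa,\cdot)$ is Lipschitz, locally uniformly in $\kappa>0$;
\item for every $z\in Z$, the function $F(\cdot,z)$ is not identically zero.
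\end{enumerate}
Then for almost every $(\kappa_1,\dots,\kappa_6)$, the six functions $F(\kappa_i,\cdot)$ have no common zero.
\end{lem}

\begin{proof}
Apply \eqref{two} and Cauchy's estimates to $F(\cdot,z)-F(\cdot,z')$. It follows that each $\partial_\kappa^jF$ is H\"older continuous in $z$ with exponent $\frac9{10}$, locally uniformly in $\kappa$.

Every zero of $F(\cdot,z)$ has finite order. So the zero set of $F$ is covered by countably many sets
$$
\Sigma=\{(\kappa,z)\in I\times Z:\ \partial_\kappa^jF=0,\ |\partial_\kappa^{j+1}F|\ge1/l\},
$$
where $I$ is a compact interval with $|I|\sup_{I\times Z}|\partial_\kappa^{j+2}F|\le1/l$. For two points of $\Sigma$, Taylor's formula gives
$$
\frac{|\kappa-\kappa'|}{2l}\le|\partial_\kappa^jF(\kappa',z)|=|\partial_\kappa^jF(\kappa',z)-\partial_\kappa^jF(\kappa',z')|\le C|z-z'|^{9/10}.
$$
Thus $\Sigma$ is the graph of a H\"older function of $z$. The exceptional $(\kappa_1,\dots,\kappa_6)$ therefore lie in countably many images of subsets of $\RR^5$ under $\frac9{10}$-H\"older maps. Their Hausdorff dimension is at most $50/9<6$.
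\end{proof}

Given $\kappa_1,\dots,\kappa_6$, we write $\Theta^i$ for a map $\Theta$ computed with $\kappa=\kappa_i$, and $\bT=(\Theta^1,\dots,\Theta^6)$. Let $K$ be the union of the two hulls of $U$.

\begin{prop}\label{generic}
Fix a small $\delta$. For almost every $(\kappa_1,\dots,\kappa_6)\in[1,2]^6$ there is $c>0$ such that
$$
|\bT_N^a(q)-\bT_N^a(p)|\ge c\,|q-p|
$$
for all $N\in\NN$, $a\in[0,1]$, $p\in K$ and $q\in\RR^2$.
\end{prop}

\begin{proof}
In this proof the constants may depend on $\delta$. Fix $N\in\NN\cup\{\infty\}$. We apply Lemma \ref{count} to the functions
$$
F(\kappa,a,p,q)=\Theta_N^{a,\kappa}(q)-\Theta_N^{a,\kappa}(p)\quad\text{and}\quad F(\kappa,a,p,e)=\nabla\Theta_N^{a,\kappa}(p)e.
$$
Here $p\in K$, $|e|=1$ and $q\ne p$. The point $q$ either equals $P_\infty$ or belongs to one of countably many compact sets exhausting $\RR^2\setminus\{P_\infty\}$. Let $K'$ be a small compact neighborhood of $K$. Near $K'$ the drift equals $aU$. We check the three hypotheses.

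{\bf(1)} By Lemma \ref{static}, $w_j$ is holomorphic for $\operatorname{Re}\kappa>0$, with $\|w_j\|_{C^1}\le C^{j+1}$ locally uniformly in $\kappa$. For real $\kappa$, Lemmas \ref{chain} and \ref{interior} give, again locally uniformly,
\begin{equation}\label{wj}
\|w_j\|_{L^\infty}+\|w_j\|_{C^2(K')}\le C2^{-j}.
\end{equation}
By \eqref{two} with $\tau$ close to $1$, the series $\sum w_j(q)$ and $\sum\nabla w_j(p)$ converge uniformly in a complex neighborhood of each $\kappa>0$.

{\bf(2)} Away from $P_\infty$ the drifts are locally bounded in every $C^m$, uniformly in $N$. By Lemma \ref{interior} the same is true of $\Theta_N$. This gives the Lipschitz bounds in $p$, $q$ and $e$. For finite $N$, the difference $\Theta_N^a-\Theta_N^{a'}$ solves an equation with source $(a'-a)U\cdot\nabla\Theta_N^{a'}$. By Lemmas \ref{max} and \ref{interior}, it is $O(|a-a'|)$ in $L^\infty(\RR^2)\cap C^2(K')$, uniformly in $N$. The bound passes to $N=\infty$.

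{\bf(3)} As $\kappa\to\infty$, Lemma \ref{max} gives $\|\Theta_N-x\|_{L^\infty}\to0$ for finite $N$. By Lemma \ref{chain}(1) this remains true for $N=\infty$. By Lemma \ref{interior}, applied with the drift divided by $\kappa$, the convergence also holds in $C^1(K')$. So $F$ tends to $q-p$ or to $e$, and neither is zero.

Hence, for almost every choice of the diffusivities, for all $N\le\infty$ and all $a$, the map $\bT_N^a$ is an immersion at each $p\in K$ and takes the value $\bT_N^a(p)$ only at $p$. By \eqref{wj} and the bound in (2), $\bT_N^a-x$ depends continuously on $(N,a)$ in $L^\infty(\RR^2)\cap C^2(K')$. The set $(\NN\cup\{\infty\})\times[0,1]$ is compact, and this gives a uniform constant for bounded $q$. For large $q$ we use the bound on $\Theta_N-x$.
\end{proof}

From now on $\delta$ is the inverse of a large integer. We fix distinct $\kappa_1,\dots,\kappa_6\in[1,2]$ for which Proposition \ref{generic} holds for all these $\delta$. Constants may depend on this choice.

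\subsection{Blocks}
Proposition \ref{generic} concerns the outermost cell of a chain. This is why we switch the cells on from the inside. We also add a small pair at the end of the chain, in order to obtain a point at rest whose value is taken nowhere else.

\begin{prop}\label{block}
For every small $r>0$ there exist a number $H\ge|\log r|$, a point $P_*$ with $B(P_*,2r)\subset B_1$, and a path of flows
$$
\cU(s)=\sum_{j=0}^Na_j(s)U_j,\qquad s\in\RR,\qquad N+1\le H,
$$
such that $\log H=o(|\log r|)$ as $r\to0$. Each $U_j$ is the sum of one or two pairs, and $K_j$ denotes the union of their hulls. All the hulls are disjoint and lie in $B_1\setminus B(P_*,2r)$. The smooth functions $a_j$ vanish for $s\le\frac13$ and equal $1$ for $s\ge\frac23$, and the functions $a_j'$ have disjoint supports. Writing $\bT(s,\cdot)=\bT_{\cU(s)}$, we have the following.
\begin{enumerate}
\item For each $j$ there is a ball in $B_1$, of radius $\varrho_j\ge r$, which contains $K_j$ and the support of $\cU(s')$ for all $s'\le\max\supp a_j'$. For $s\in\supp a_j'$, $p\in K_j$ and $q\in\RR^2$,
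$$
\|\partial_s\cU(s)\|_{L^\infty}+\sup_{s'}\|\cU(s')\|_{5,B(p,\varrho_j/H)}\le H\varrho_j^{1-\beta},
$$
$$
|\bT(s,q)-\bT(s,p)|\ge H^{-1}|q-p|.
$$
\item We have $|(r\nabla\Theta^i(1,P_*))^{-1}|\le H$ for each $i$ and, for $q\in\RR^2$,
$$
|\bT(1,q)-\bT(1,P_*)|\ge H^{-1}\big(\min(1,|q-P_*|/r)+|q-P_*|\big).
$$
\item We have $\|\operatorname{curl}\cU(1)\|_{L^\infty}\ge1$. For every $m$, the $C^m$ norms of $\cU$ and $\cU^\flat$ in $(s,x)$ are at most $C_mr^{-C_m}$.
\end{enumerate}
\end{prop}

\begin{proof}
We first fix $\delta$ and $N\ge1$. The letter $H$ denotes quantities of the form $C(\delta)C^N$, with $C$ independent of $\delta$, which may increase from line to line. Let $U_0,\dots,U_{N-1}$ be the chain of the previous section, with $a=1$, and let $\bT=\bT_{N-1}$.

\underline{\it Step 1: the image of $\bT$.}
Any fixed disc can be covered by $C(\delta)(N+1)$ balls $B$ such that, on $2B$, the drift rescaled to unit size is bounded in $C^4$ by $C(\delta)$. To see this, cover $B(P_j,2\rho^j)\setminus B(P_{j+1},2\rho^{j+1})$ by balls of radius $\rho^{j+1}/2$ centered in this set; their doubles meet only the support of $U_j$. The exterior of $B_2$ and the last ball $B(P_N,2\rho^N)$ are treated in the same way. By Lemma \ref{interior}, $\|\bT\|_{1,B}\le C(\delta)$ on each ball. Since $\bT-x$ is bounded, we conclude that for $\epsilon\le1$ the part of $\bT(\RR^2)$ in a fixed ball of $\RR^{12}$ is covered by $H\epsilon^{-2}$ balls of radius $\epsilon$.

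\underline{\it Step 2: the last pair.}
We work in the variable $y=(x-P_N)/\rho^N$. The chain vanishes on $B_4$. By Lemmas \ref{interior} and \ref{chain}, each $\Theta^i$ has bounded derivatives of all orders on $B_2$, and
\begin{equation}\label{bilip}
|\Theta^i(y)-\Theta^i(y')|\ge H^{-1}|y-y'|\qquad\text{for }y,y'\in B_2.
\end{equation}
Let $\sigma>0$ be small, and let $y_0\in B_{1/2}$ and $a\in[0,\sigma]$. We add to the chain the copy of $aV$ in $B(y_0,\sigma)$, where $V$ is the pair in \eqref{evec}. This changes $\Theta^i$ into $\Theta^i+w^i$.

To compute $w^i$, we first freeze $\nabla\Theta^i$ at $y_0$ in its source, which costs $O(a\sigma^2)$ by Lemma \ref{max}. We then remove the chain from the drift, which costs $O(a\sigma^{3-\beta})$ by \eqref{ins}. Finally we use $W_{aV}z=-\frac a\kappa\Gamma\star V+O(a^2)$. The result is, uniformly on $\RR^2$,
$$
w^i(y)=-\frac{a\sigma}{\kappa_i}\nabla\Theta^i(y_0)\,(\Gamma\star V)\Big(\frac{y-y_0}{\sigma}\Big)+O(\sigma^3).
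$$
In particular $w^i=O(\sigma^3)$ for $|y|\ge1$. Lemma \ref{interior}, on balls of radius $\sigma$, gives $|\nabla w^i|\lesssim\sigma$ on $B_1$. Setting $\tau=a\sigma\in[0,\sigma^2]$, we also find that the new value at $y_0$ is
$$
\Phi(y_0,\tau)+O(\sigma^3),\qquad\Phi(y_0,\tau):=\big(\Theta^i(y_0-\tau e_*/\kappa_i)\big)_{1\le i\le6}.
$$

Since $e_*\ne0$ and $\kappa_1\ne\kappa_2$, \eqref{bilip} shows that $\Phi$ contracts distances by a factor at most $H$. The preimage of a ball of radius $2\epsilon$ thus has three-dimensional measure at most $H\epsilon^3$. By Step 1, the set of $(y_0,\tau)$ for which $\Phi(y_0,\tau)$ is within $\epsilon$ of $\bT(\RR^2)$ has measure at most $H\epsilon$. The whole parameter set has measure $\frac\pi4\sigma^2$.

Take $\epsilon=\sigma^{5/2}$ and $\sigma=\sigma_N=(C(\delta)C^N)^{-1}$ with large enough constants. We can then choose $(y_0,\tau)$ outside the exceptional set. Let $U_N$ be the corresponding pair and $P_*=P_N+\rho^Ny_0$. For $|y|\ge1$, the new values at $y$ and $y_0$ differ by at least $\sigma^{5/2}-C\sigma^3\ge\sigma^3$. On $B_1$, the inequality \eqref{bilip} persists for $\Theta^i+w^i$. Together with the boundedness of the corrector, this proves (2) for every $r$ such that
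\begin{equation}\label{rN}
\sigma_{N+1}\rho^{N+1}<8r\le\sigma_N\rho^N.
\end{equation}
For such $r$, the ball $B(P_*,2r)$ meets no hull.

\underline{\it Step 3: the path.}
Divide $[\frac13,\frac23]$ into $N+1$ equal intervals. In their interiors we raise $a_N,a_{N-1},\dots,a_0$ from $0$ to $1$, in this order, using a fixed increasing profile. Set $\varrho_j=\rho^j$ for $j<N$ and $\varrho_N=\sigma\rho^N$. The assertions of (1) on $\cU$ are then immediate.

While $a_N$ varies, only $U_N$ is present, and $|\nabla\Theta^i-I|\lesssim\sigma$ on $\RR^2$ by Lemmas \ref{max} and \ref{interior}. Suppose now that $a_j$ varies, with $j<N$, and rescale $B(P_j,\rho^j)$ to $B_1$. The flow is then that of Proposition \ref{generic}, plus the last pair. By Lemmas \ref{chain}(1), \ref{max} and \ref{interior}, this pair changes $\bT$ by at most $C(\delta)\sigma^2$ in $L^\infty(\RR^2)\cap C^1(K')$. The inequality of Proposition \ref{generic} therefore persists with $c/2$, if the constant $C(\delta)$ in $\sigma_N$ was taken large enough. It is invariant under scaling, and (1) follows.

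\underline{\it Step 4: choice of $N$ and $\delta$.}
Given a small $r$, define $N$ by \eqref{rN}. Since $\delta^N\ge r$, we have $H\le C(\delta)r^{-C/|\log\delta|}$. All the pairs are copies in balls of radius at least $r$, so the norms in (3) are at most $C(m,\delta)r^{-2m}$. It remains to let $\delta=\delta(r)$ tend to zero slowly enough, and to replace $H$ by $\max(H,|\log r|)$.
\end{proof}

\section{Proof of Theorem \ref{linear}}

\subsection{The data and the velocity}
We write $\theta=(\theta^0,\theta')$, with $\theta^0\in\RR$ and $\theta'=(\theta^1,\dots,\theta^6)\in(\RR^2)^6$. The component $\theta^i$ has diffusivity $\kappa_i$, where $\kappa_0:=\kappa_1$. Accordingly we set $\Theta^0=\Theta^1$. The role of $\theta'$ is to determine the position, and that of $\theta^0$ is to determine the time.

It is convenient to use a slow time $t\in[0,1[$, in which \eqref{td} reads
\begin{equation}\label{slow}
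\eps\partial_t\theta^i+\kappa_i\LL\theta^i+v\cdot\nabla\theta^i=0.
\end{equation}
The parameter $\eps\in]0,1]$ will be fixed last, and the blow-up time is $T=1/\eps$.

Let $G(x)=e^{-|x|^2/2}$ and
$$
\theta_*^0=e^{-t\kappa_0\LL}G,\qquad\theta_*^i=-\nabla e^{-t\kappa_i\LL}G\quad(1\le i\le6).
$$
With $L=\eps^{-1/\beta}$, the function $\theta_0(t,x)=L\theta_*(t,x/L)$ solves \eqref{slow} with $v=0$. We take $\theta_{\rm in}=\theta_0(0,\cdot)$.

By subordination, $e^{-t\kappa\LL}G$ is a positive mixture of centered Gaussians. So for $t\in[0,1]$ and $i\ge1$, the map $\theta_*^i(t,\cdot)$ vanishes only at the origin, where its gradient is a positive multiple of $I$. At the origin we also have $\theta_*^0>0$, $\nabla\theta_*^0=0$ and $\partial_t\theta_*^0<0$. Consequently there is $c_1>0$ such that for $|x|\le c_1$ and $t\in[0,1]$,
\begin{equation}\label{star}
\begin{gathered}
|\theta_*'(t,x)|\ge c_1|x|,\qquad|\theta_*^0(t,x)-\theta_*^0(t,0)|\le\tfrac12|\theta_*'(t,x)|,\\
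-\partial_t\theta_*^0(t,x)\ge c_1+4|\partial_t\theta_*'(t,x)|.
\end{gathered}
\end{equation}
Since $\theta_*$ tends to zero at infinity, we also have
\begin{equation}\label{far}
\inf\big\{|\theta_*(t',x)-\theta_*(t,0)|:\ t,t'\in[0,1],\ |x|\ge c_1\big\}>0.
\end{equation}
We set $\Omega=B_{c_1L}$.

We now define the velocity, which does not depend on $\eps$. Fix large constants $m_0$, $J_0$, $n_0$ and $X_0$, in this order, and set $R_0=1$, $x_0=0$. Given $R_k$, $x_k$, $m_k$ and $J_k$, define $r_k\in]0,1[$ by
$$
|\log r_k|=\sqrt{X_k\log J_k},\qquad X_k=X_0+|\log R_k|.
$$
Let $\cU_k$, $H_k$ and $P_{*,k}$ be given by Proposition \ref{block} with $r=r_k$, and set
$$
\gamma_k=(H_kJ_k)^{-n_0},\qquad\ell_k=\gamma_kR_k,\qquad R_{k+1}=r_k\ell_k,\qquad x_{k+1}=x_k+\ell_kP_{*,k},
$$
$$
m_{k+1}=H_k\gamma_km_k,\qquad J_{k+1}=H_k^5J_k.
$$
The number $m_k$ will bound the oscillation of $\theta$ at scale $R_k$, and $J_k$ the distortion of $\theta$. Since $X_0$ is large, all the $r_k$ are small and all the $H_k$ are large. In particular $R_k\le2^{-k}$, $J_k\ge2^k$ and $m_k\le m_0$.

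Since $r_k\to0$, we have $\log H_k=o(|\log r_k|)$. Summing, and using $\sum_{j<k}|\log r_j|\le X_k$, we get $\log J_k=o(X_k)$. The definition of $r_k$ then gives $|\log r_k|=o(X_k)$ and $\log J_k=o(|\log r_k|)$. Hence $|\log\gamma_k|=o(|\log r_k|)$, and a second summation gives $|\log m_k|=o(X_k)$. We have proved that
\begin{equation}\label{sub}
2^k+H_k+J_k+r_k^{-1}+\gamma_k^{-1}+m_k^{-1}\le R_k^{-o(1)}.
\end{equation}

Let $t_k=1-2^{-k}$ and $D_k=B(x_k,R_k)$, and define
$$
v=\sum_{k\ge0}v_k,\qquad v_k(t,x)=\ell_k^{1-\beta}\,\cU_k\Big(2^{k+1}(t-t_k),\frac{x-x_k}{\ell_k}\Big).
$$
The block $v_k$ is switched on during the middle third of $[t_k,t_{k+1}]$. Its hulls lie in $B(x_k,\ell_k)\setminus2D_{k+1}$, and $2D_{k+1}\subset B(x_k,\ell_k)$. So all the hulls are disjoint, and the earlier blocks vanish on $2D_k$. By \eqref{euler}, in the original time $v$ solves the Euler equation of Theorem \ref{linear} with
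$$
f_k=\eps\,\partial_tv_k^\flat.
$$
For $t\ge t_{k+1}$ we have $\|\omega(t)\|_{L^\infty}\ge\ell_k^{-\beta}$, so the vorticity blows up. By Proposition \ref{block}(3) and \eqref{sub}, for all $l,m\in\NN$,
\begin{equation}\label{vk}
\|\partial_t^lv_k\|_{m,2D_k}+\|\partial_t^lv_k^\flat\|_{m,2D_k}\le R_k^{1-\beta-o(1)}.
\end{equation}
This proves assertion (1) of the theorem.

\subsection{A priori estimates}
Let $\theta_k$ be the solution of \eqref{slow} on $[0,1]$ with drift $v_0+\dots+v_{k-1}$ and datum $\theta_{\rm in}$. It is smooth with values in $H^\infty$, and $\theta=\theta_k$ for $t\le t_k$. Equations are understood for each component $\theta^i$, with $\kappa=\kappa_i$.

\begin{lem}\label{crude}
For all $l,m\in\NN$ and $k'\in\{k,k+1\}$, uniformly in $t$ and $\eps$,
$$
\|\partial_t^l(\theta_{k'}-\theta_0)\|_{L^\infty}+R_k\|\partial_t^l\nabla\theta_{k'}\|_{m,D_k}\le R_k^{-o(1)}.
$$
\end{lem}

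\begin{proof}
Set $\phi_0=\chi\,(\theta_0-\theta_0(t,0))$. All its derivatives are bounded uniformly in $\eps$. The function $g_k=\theta_k-\theta_0+\phi_0$ equals $\phi_0$ for small $t$, and $\nabla g_k=\nabla\theta_k$ on $B_1$. With the drift of $\theta_k$ it solves $(\eps\partial_t+\cA)g_k=S$, where $S=\eps\partial_t\phi_0+\kappa\LL\phi_0$. Differentiating in time,
\begin{equation}\label{dtg}
(\eps\partial_t+\cA)\partial_t^lg_k=\partial_t^lS-\sum_{j<k}\sum_{l'=1}^l\binom l{l'}\partial_t^{l'}v_j\cdot\nabla\partial_t^{l-l'}g_{j+1}.
\end{equation}
We have used that $g_k=g_{j+1}$ at the times when $v_j$ varies. By \eqref{Lphi}, $|\partial_t^lS|\le C_l\varpi_1$.

We argue by induction on $l$. By \eqref{vk} and the induction hypothesis, the terms of index $j$ are supported in $D_j$, and each of their norms $\|\cdot\|_{m,D_j}$ is at most $R_j^{-\beta-o(1)}$. Lemma \ref{max} gives $\|\partial_t^lg_{k'}\|_{L^\infty}\le R_k^{-o(1)}$. On $2D_k$ the drift is $0$ or $v_k$, so Lemma \ref{interior} and \eqref{vk} give the bounds on the space derivatives.
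\end{proof}

The set $[t_k,t_{k+1}]\times D_k$ contains a neighborhood of $\supp f_k$ of the required size, and $\theta=\theta_{k+1}$ there. So once $\eps$ is fixed, Lemma \ref{crude} gives assertion (2).

We next compare the solution with the stationary correctors. We will prove by induction that, for $t\in[t_k,1]$,
\begin{equation}\label{I1}
\|\nabla\theta_k(t)\|_{5,D_k}\le G_k:=m_k/R_k.
\end{equation}
At level $k$ we use the notation
$$
w=\theta_{k+1}-\theta_k,\qquad M(t)=\nabla\theta_k(t,x_k),\qquad W(t)=W_{v_k(t)}x,\qquad\Theta=x+W.
$$
The product $MW$ stands for $(M^iW^i)_{0\le i\le6}$, and similarly for $M\Theta$.

\begin{lem}\label{compare}
There is $\eps_0>0$ such that the following holds for all $\eps\le\eps_0$ and all $k$. Assume \eqref{I1}. Let $t\ge t_k$, and suppose that for all $t'\le t$ the flow $v_k(t')$ is supported in a ball $B(\bar x,\ell)\subset B(x_k,\ell_k)$ with $\ell\ge R_{k+1}$. Then on $[t_k,t]$,
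$$
\|w-MW\|_{L^\infty}\lesssim\gamma_kG_k\ell,\qquad\|w\|_{L^\infty}\lesssim G_k\ell.
$$
\end{lem}

\begin{proof}
With the drift of $\theta_{k+1}$ we have $(\eps\partial_t+\cA)w=-v_k\cdot\nabla\theta_k$ and $w(t_k)=0$. By \eqref{univ}, $\|W\|_{L^\infty}\lesssim\ell$. Center the functions $\chi_R$ and $\varpi_R$ at $\bar x$, and set
$$
\bar w=\chi_{R_k/2}MW,\qquad\phi=\chi_\ell\big(\theta_k-\theta_k(t',\bar x)-M(x-\bar x)\big).
$$
By \eqref{I1}, $|\phi|+\ell|\nabla\phi|\lesssim\gamma_kG_k\ell$. The earlier blocks vanish on the supports of $\bar w$ and $\phi$, so a direct computation gives
$$
(\eps\partial_t+\cA)(w-\bar w+\phi)=\kappa\LL\phi-\kappa M[\LL,\chi_{R_k/2}]W+\eps\partial_t(\phi-\bar w).
$$
By \eqref{Lphi} and \eqref{comm}, the first two terms are bounded by $C\gamma_kG_k\ell\,(\varpi_\ell+\varpi_{R_k})$.

For the last term, note that $\cA_{v_k}\partial_tW=-\partial_tv_k\cdot\nabla\Theta$. Lemmas \ref{static} and \ref{max} and Proposition \ref{block}(3) give $\|\partial_tW\|_{L^\infty}\lesssim2^kr_k^{-C}\ell_k$. Together with Lemma \ref{crude}, this shows that $|\partial_t(\phi-\bar w)|\le R_k^{-o(1)}$. This function is supported in $B(\bar x,R_k)$. Lemma \ref{max} now yields
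$$
\|w-\bar w\|_{L^\infty}\le C\gamma_kG_k\ell+\eps R_k^{\beta-o(1)}.
$$
By \eqref{sub}, $\gamma_kG_k\ell\ge\gamma_k^2r_km_k\ge R_k^{o(1)}$. So the second term is smaller than the first for all $k$, provided $\eps$ is small. Finally $\|\bar w-MW\|_{L^\infty}\lesssim\gamma_kG_k\ell$ by \eqref{comm}.
\end{proof}

\subsection{Separation in space}
Set $\tau_k=1-2^{-k-1}$. We prove, together with \eqref{I1}, that for all $t\in[t_k,1]$, $\xi\in\RR^2$, $q\in\Omega$ and $1\le i\le6$,
\begin{gather}
|M^i\xi|\ge\frac{G_k}{J_k}|\xi|,\qquad|M^0\xi|\le\tau_k|M^1\xi|,\label{I2}\\
|\theta_k'(t,q)-\theta_k'(t,x_k)|\ge\frac{m_k}{J_k}\min\Big(1,\frac{|q-x_k|}{R_k}\Big),\label{I3}\\
|\theta_k^0(t,q)-\theta_k^0(t,x_k)|\le\tau_k|\theta_k'(t,q)-\theta_k'(t,x_k)|.\label{I4}
\end{gather}
For $k=0$ these follow from the properties of $\theta_*$, in particular \eqref{star}, if $m_0$ and $J_0$ are large. Assume \eqref{I1}--\eqref{I4} at level $k$. We drop the index $k$ from $H_k,J_k,\gamma_k$ and consider two kinds of points $(t,p)$.

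$\bullet$ \emph{Active points.} The coefficient $a_j$ of the $k$-th block varies at time $t$, in the sense that the corresponding $s$ belongs to $\supp a_j'$, and $p\in x_k+\ell_kK_j$. We set $\ell=\varrho_j\ell_k$ and $\ell'=\ell/(2H)$. Every point of $\supp f_k$ is active.

$\bullet$ \emph{Terminal points.} Here $t\in[t_{k+1},1]$ and $p=x_{k+1}$. We set $\ell=\ell_k$ and $\ell'=R_{k+1}$.

In both cases Lemma \ref{compare} applies with this value of $\ell$. Moreover, Proposition \ref{block} gives $\|v_k(t')\|_{5,B(p,2\ell')}\le H^3\ell'^{\,1-\beta}$ for all $t'$, and
\begin{equation}\label{model}
|\bT(q)-\bT(p)|\ge H^{-3}\ell\,d(q),\qquad d(q):=\min\Big(1,\frac{|q-p|}{\ell'}\Big)+\frac{|q-p|}{\ell}.
\end{equation}
Apply Lemma \ref{interior} with $m=2$ to $w$ and to $W$. Using \eqref{I1} and Lemma \ref{compare}, we get
\begin{equation}\label{C2}
\|w\|_{2,B(p,\ell')}+\|MW\|_{2,B(p,\ell')}\le H^CG_k\ell.
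\end{equation}
Here and below, the exponent $C$ does not depend on $n_0$. Interpolating with Lemma \ref{compare}, we obtain
\begin{equation}\label{C1}
\ell'\|\nabla(w-MW)\|_{L^\infty(B(p,\ell'))}\le H^C\gamma^{1/2}G_k\ell.
\end{equation}

Let $q\in\Omega$ and $\Delta=\theta_{k+1}(t,q)-\theta_{k+1}(t,p)$. We claim that there is $\zeta=(\zeta^0,\zeta')\in\RR^{13}$ such that
\begin{equation}\label{claim}
|\Delta-\zeta|\le\gamma^{1/4}|\zeta'|,\qquad|\zeta^0|\le\tau_k|\zeta'|,\qquad|\zeta'|\ge\frac{G_k\ell}{JH^3}\min\Big(1,\frac{|q-p|}{\ell'}\Big).
\end{equation}

\underline{\it Case $|q-x_k|\le\gamma^{1/2}R_k$.}
Take $\zeta=M(\Theta(q)-\Theta(p))$. Since $\Theta^0=\Theta^1$, \eqref{I2} gives $|\zeta^0|\le\tau_k|\zeta'|$. By \eqref{I2} and \eqref{model}, $|\zeta'|\ge G_k\ell\,d(q)/(JH^3)$. Now write
$$
\theta_{k+1}-M\Theta=(\theta_k-Mx)+(w-MW).
$$
On the segment $[p,q]$, the gradient of the first term is $O(\gamma^{1/2}G_k)$ by \eqref{I1}. For the second term we use \eqref{C1} if $|q-p|\le\ell'$, and Lemma \ref{compare} otherwise. We get $|\Delta-\zeta|\le H^C\gamma^{1/2}G_k\ell\,d(q)$. As $\gamma=(HJ)^{-n_0}$, the claim follows if $n_0$ is large.

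\underline{\it Case $|q-x_k|>\gamma^{1/2}R_k$.}
Take $\zeta=\theta_k(t,q)-\theta_k(t,x_k)$. By \eqref{I3}, $|\zeta'|\ge\gamma^{1/2}m_k/J\ge G_k\ell$. By \eqref{I1} and Lemma \ref{compare}, $|\Delta-\zeta|\lesssim\gamma m_k$. With \eqref{I4}, this proves the claim.

Since $4\gamma^{1/4}\le\tau_{k+1}-\tau_k$, we deduce from \eqref{claim} that
\begin{equation}\label{sep}
|\Delta^0|\le\tau_{k+1}|\Delta'|,\qquad|\Delta'|\ge\frac{G_k\ell}{2JH^3}\min\Big(1,\frac{|q-p|}{\ell'}\Big).
\end{equation}

At terminal points $G_k\ell=m_{k+1}/H$, so \eqref{sep} gives \eqref{I3} and \eqref{I4} at level $k+1$. At the same points, \eqref{I1} and \eqref{C1} give
$$
R_{k+1}\nabla\theta_{k+1}^i(t,x_{k+1})=R_{k+1}M^i\nabla\Theta^i(x_{k+1})+O(H^C\gamma^{1/2}G_k\ell_k).
$$
For $i\ge1$, the least singular value of the main term is at least $G_k\ell_k/(JH)$, by \eqref{I2} and Proposition \ref{block}(2). The error is smaller than this by a factor $\gamma^{1/4}$, and \eqref{I2} follows at level $k+1$ as above. Finally, the drift of $\theta_{k+1}$ vanishes on $2D_{k+1}$. Lemmas \ref{interior} and \ref{compare} give $\|w\|_{6,D_{k+1}}\lesssim\gamma m_k$, whence
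$$
R_{k+1}\|\nabla\theta_{k+1}\|_{5,D_{k+1}}\le C\gamma m_k\le m_{k+1}.
$$
This is \eqref{I1} at level $k+1$, and the induction is complete. In particular \eqref{C2} and \eqref{sep} hold at all active points, where $\theta=\theta_{k+1}$.

\subsection{Separation in space and time}
We first improve Lemma \ref{crude} for one time derivative. At an active point, \eqref{I1} and \eqref{C2} give $|\nabla\theta|\le H_k^CG_k$, and Proposition \ref{block}(1) gives $|\partial_tv_k|\le2^{k+1}H_k\ell^{1-\beta}$. So $|\partial_tv_k\cdot\nabla\theta|$ is bounded by a sum of at most $H_k$ translates of functions $2^kH_k^CG_k\ell\,\varpi_\ell$, with $\ell\le\ell_k$. The sum of the coefficients is at most $2^kH_k^C\gamma_km_0\le2^{-k}m_0$ when $n_0$ is large. Lemma \ref{max}, applied to \eqref{dtg} with $l=1$, and an integration in time give
\begin{equation}\label{dt}
\|\partial_t(\theta-\theta_0)\|_{L^\infty}+\|\theta-\theta_0\|_{L^\infty}\le C\qquad\text{on }[0,1[,
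\end{equation}
with $C$ independent of $\eps$.

Let $(t,p)\in\supp f_k$ and $(t',q)\in[0,1[\times\RR^2$. We now fix $\eps\le\eps_0$ so small that $L$ is large. If $q\notin\Omega$, then \eqref{far} and \eqref{dt} give
$$
|\theta(t',q)-\theta(t,p)|\ge cL-C\ge1.
$$
If $q\in\Omega$, write $\theta(t',q)-\theta(t,p)=\Delta+\zeta$, where
$$
\Delta=\theta(t,q)-\theta(t,p),\qquad\zeta=\theta(t',q)-\theta(t,q).
$$
By \eqref{star} and \eqref{dt}, $-\partial_t\theta^0\ge1+2|\partial_t\theta'|$ on $\Omega$. Hence $|\zeta^0|\ge|t-t'|+2|\zeta'|$. On the other hand $|\Delta^0|\le|\Delta'|$ by \eqref{sep}. Thus $\zeta$ and $\Delta$ lie in two fixed closed symmetric cones that meet only at the origin, and
$$
|\Delta+\zeta|\gtrsim|\zeta|+|\Delta|\ge|t-t'|+\frac{G_kR_{k+1}}{2J_kH_k^3}\min\Big(1,\frac{|q-p|}{R_k}\Big).
$$
Since $G_kR_{k+1}=r_k\gamma_km_k$, assertion (3) follows from \eqref{sub}. Returning to the original time only changes the constants. This proves Theorem \ref{linear}.\qed

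\section{Proof of Theorems \ref{main} and \ref{global}}

\subsection{Construction of the equation of state}
We keep the objects of Theorem \ref{linear}. It suffices to find $b\in C_c^\infty(\RR^{13}\setminus\{0\})$ such that $b(\theta)=\sum_kf_k$ on $[0,T[\times\RR^2$.

Fix $k$ and work in the variables $z=(t,x/R_k)$. By assertions (2) and (3), there is a number $A$ with $3\le A\le R_k^{-o(1)}$ such that, for $z_0\in\supp f_k$, the bounds of (2) hold on $B(z_0,1/A)$, we have $\|\theta\|_{C^2(B(z_0,1/A))}\le A$, and
\begin{equation}\label{emb}
|\theta(z)-\theta(z_0)|\ge A^{-1}\min(1,|z-z_0|)\qquad\text{for all }z.
\end{equation}
In particular $d\theta(z_0)$ has a left inverse $\Pi:\RR^{13}\to\RR^3$ of norm at most $A$. The map $\Phi(z)=\Pi(\theta(z)-\theta(z_0))$ satisfies $|d\Phi-I|\le\frac12$ on $B(z_0,A^{-3})$. It is therefore a diffeomorphism of this ball onto an open set, and each derivative of its inverse is at most $R_k^{-o(1)}$.

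With a partition of unity, write $f_k$ as a sum of at most $CA^{18}$ functions $g$, each supported in a ball $B(z_0,A^{-6})$ with $z_0\in\supp f_k$, and satisfying $\|g\|_{C^m}\le R_k^{1-\beta-o(1)}$ for every $m$. For each of them define
$$
b_g(\xi)=\widetilde\chi\big(A^5(\xi-\theta(z_0))\big)\;(g\circ\Phi^{-1})\big(\Pi(\xi-\theta(z_0))\big),\qquad\xi\in\RR^{13}.
$$
Here $g\circ\Phi^{-1}$ is extended by zero, and $\widetilde\chi$ is the analogue of $\chi$ on $\RR^{13}$.

We claim that $b_g\circ\theta=g$ everywhere. If the cut-off factor does not vanish at $\xi=\theta(z)$, then \eqref{emb} gives $|z-z_0|\le2A^{-4}<A^{-3}$, so the second factor equals $g(z)$. If $g(z)\ne0$, then $|\theta(z)-\theta(z_0)|\le A^{-5}$, so the cut-off factor equals $1$. This proves the claim.

Let $b_k$ be the sum of the functions $b_g$. Then $b_k\circ\theta=f_k$ and
$$
\|b_k\|_{C^m(\RR^{13})}\le R_k^{1-\beta-o(1)}\qquad\text{for every }m.
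$$
Since $\beta<1$ and $R_k\le2^{-k}$, the series $b=\sum_kb_k$ converges in every $C^m$. Its support lies within distance $1$ of the values taken by $\theta$ on the supports of the $f_k$. These values are bounded. By \eqref{dt} they satisfy $\theta^0\ge cL-C>2$. Hence $b\in C_c^\infty(\RR^{13}\setminus\{0\})$, and $(v,\theta)$ solves \eqref{bouss}. It belongs to $C([0,T[;H^\infty)$, and its vorticity blows up at time $T$. This proves Theorem \ref{main}.\qed

\subsection{Global existence}\label{secglobal}
Let $\LL$ be as in Theorem \ref{global}, and let $\Delta_q$, $q\ge-1$, be the Littlewood--Paley operators. We use two known facts. First, solutions of \eqref{td} satisfy $\|\theta(t)\|_{L^p}\le\|\theta_{\rm in}\|_{L^p}$ componentwise, for $1\le p\le\infty$. Second, for $q\ge0$,
$$
\int_{\RR^2}(\LL\Delta_qf)(\Delta_qf)^5dx\ge c\,2^q(q+1)^{-1/2}\|\Delta_qf\|_{L^6}^6.
$$
For $\DD^\beta$ these follow from \cite{CC} and \cite{CMZ}. For the logarithmic operator they follow from Theorems 1.1 and 1.3 of \cite{Hmidi}.

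Since $\theta$ is bounded, the equation $\partial_t\omega+v\cdot\nabla\omega=\partial_1(b(\theta))$ gives
\begin{equation}\label{vort}
\|\omega(t)\|_{L^p}\le\|\omega(0)\|_{L^p}+C\int_0^t\|\nabla\theta\|_{L^p}\,dt',\qquad p\in\{6,\infty\}.
\end{equation}
By the usual $H^s$ energy estimates and the logarithmic inequality of \cite{BKM}, the local solution can therefore be continued as long as $\|\nabla\theta\|_{L^\infty}$ stays bounded.

Set $Y(t)=e+\sup_{t'\le t}\|\omega(t')\|_{L^6}$. Let $h_q$ be the kernel of $\Delta_q$. As $\textnormal{div}\,v=0$,
$$
[\Delta_q,v\cdot\nabla]\theta(x)=\int\nabla h_q(y)\cdot\big(v(x-y)-v(x)\big)\big(\theta(x-y)-\theta(x)\big)dy.
$$
This gives the following variant of a commutator estimate from \cite{HKR}:
$$
\|[\Delta_q,v\cdot\nabla]\theta\|_{L^6}\lesssim2^{-qs}\,Y\,\|\theta\|_{C^s},\qquad s\in\{0,\tfrac12\}.
$$
The $L^6$ estimate for $\Delta_q\theta$ then yields, for $q\ge0$,
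$$
\|\Delta_q\theta(t)\|_{L^6}\lesssim\|\Delta_q\theta_{\rm in}\|_{L^6}+2^{-q(1+s)}(q+1)^{1/2}\,Y(t)\sup_{t'\le t}\|\theta(t')\|_{C^s}.
$$
With $s=0$, Bernstein's inequality gives $\|\theta\|_{C^{1/2}}\lesssim Y$. Using this bound with $s=\frac12$, we obtain
$$
2^q\|\Delta_q\theta\|_{L^6}\lesssim(q+1)^{1/2}\min\big(Y,2^{-q/2}Y^2\big).
$$
By Bernstein's inequality again, $\|\nabla\theta\|_{L^\infty}\lesssim Y^2$. By the embedding $B_{6,2}^0\hookrightarrow L^6$, we also have
$$
\|\nabla\theta\|_{L^6}\lesssim NY+2^{-N/4}Y^2\qquad\text{for every }N\ge1.
$$
Taking $N$ of order $\log Y$, we deduce from \eqref{vort} that $Y(t)\le C+C\int_0^tY\log Y\,dt'$. Hence $Y$, and with it $\|\nabla\theta\|_{L^\infty}$, is bounded on bounded time intervals. This proves Theorem \ref{global}.\qed

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing}, arXiv:2609.16470.

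\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984).

\bibitem{Brenier} Y. Brenier, \emph{Optimal transport, convection, magnetic relaxation and generalized Boussinesq equations}, J. Nonlinear Sci. 19 (2009).

\bibitem{Chae} D. Chae, \emph{Global regularity for the 2D Boussinesq equations with partial viscosity terms}, Adv. Math. 203 (2006).

\bibitem{CH} J. Chen and T. Y. Hou, \emph{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis}, arXiv:2210.07191.

\bibitem{CMZ} Q. Chen, C. Miao and Z. Zhang, \emph{A new Bernstein's inequality and the 2D dissipative quasi-geostrophic equation}, Comm. Math. Phys. 271 (2007).

\bibitem{CC} A. C\'ordoba and D. C\'ordoba, \emph{A maximum principle applied to quasi-geostrophic equations}, Comm. Math. Phys. 249 (2004).

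\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente and L. Mart\'inez-Zoroa, \emph{Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}\cap L^2$ force}, Adv. Math. (2025).

\bibitem{CF} N. Crouseilles and E. Faou, \emph{Quasi-periodic solutions of the 2D Euler equation}, Asymptot. Anal. 81 (2013).

\bibitem{Hmidi} T. Hmidi, \emph{On a maximum principle and its application to logarithmically critical Boussinesq system}, arXiv:0910.4991.

\bibitem{HKR} T. Hmidi, S. Keraani and F. Rousset, \emph{Global well-posedness for Euler-Boussinesq system with critical dissipation}, Comm. Partial Differential Equations 36 (2011).

\bibitem{HZ} T. Hmidi and M. Zerguine, \emph{On the global well-posedness of the Euler-Boussinesq system with fractional dissipation}, Physica D 239 (2010).

\bibitem{LWXY} Q. Li, J. Wu, X. Xu and Z. Ye, \emph{Global regularity of the two-dimensional fractional Boussinesq equations with critical dissipation}, arXiv:2611.08765.

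\bibitem{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958).

\bibitem{SVZ} L. Silvestre, V. Vicol and A. Zlato\v s, \emph{On the loss of continuity for super-critical drift-diffusion equations}, Arch. Ration. Mech. Anal. 207 (2013).

\bibitem{Sontag} E. D. Sontag, \emph{For differential equations with $r$ parameters, $2r+1$ experiments are enough for identification}, J. Nonlinear Sci. 12 (2002).

\bibitem{Sul} S. Sulaiman, \emph{Global existence and uniqueness for a non linear Boussinesq system in dimension two}, arXiv:1203.5045.

\bibitem{Tao} T. Tao, \emph{Finite time blowup for high dimensional nonlinear wave systems with bounded smooth nonlinearity}, arXiv:1603.01908.

\bibitem{Ye} Z. Ye, \emph{An alternative approach to global regularity for the 2D Euler-Boussinesq equations with critical dissipation}, Nonlinear Anal. 190 (2020).

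\end{thebibliography}

\end{document}
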